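# Large deviations at speed N² for the spectrum of non-Gaussian Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute exact large deviation rates at speed $N^2$ for the spectrum of Wigner matrices with non-Gaussian entries. The rate is a universal free entropy deficit plus a Cramér term for the variance of the entries. For every bounded entry law, including random signs, we prove this formula in a smooth neighbourhood of the semicircle law. For every symmetric log-concave entry law we prove it in a non-perturbative range, and we obtain the whole lower tail of the largest eigenvalue. The proof derives a Schwinger–Dyson equation without orthogonal invariance, by a cavity argument.

## 1. Introduction

Let $\nu$ be a probability measure on $\mathbb R$ with mean $0$ and variance $1$. Let $X$ be the symmetric $N\times N$ matrix with zero diagonal and $X_{ij}=x_{ij}/\sqrt N$, where the $x_{ij}$, $i<j$, are independent with law $\nu$. A diagonal of size $O(N^{-1/2})$ would not change our results. We write $\mu_X$ for the empirical spectral measure, $\lambda_1$ for the largest eigenvalue, and $\sigma$ for the semicircle law.

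### 1.1 Previous results

For Gaussian matrices, Ben Arous and Guionnet [3] proved a large deviation principle (LDP) for $\mu_X$ at speed $N^2$. Dean and Majumdar [10] computed the lower tail of $\lambda_1$. Both use the explicit joint law of the eigenvalues.

Without that formula, the *upper* tail of $\lambda_1$, which has speed $N$, is now well understood. See Guionnet–Husson [13], Cook–Ducatez–Guionnet [7], Ducatez–Guionnet–Husson [11] and Guionnet–Husson–Reker [14]. These results do not describe deviations of the bulk of the spectrum, which include the lower tail of $\lambda_1$.

For non-Gaussian entries, LDPs for $\mu_X$ are known at slower speeds, for heavy tails [4] and for sparse matrices [2]. For dense matrices with bounded entries, the best result has been the concentration bound $e^{-cN^2}$ of Guionnet and Zeitouni [15]. Augeri [2, §1.1] poses the problem for sign matrices and records that nothing beyond this bound was known. See also the introductions of [11] and [16]. Estimates for $\lambda_1$ in a shrinking window around the edge are in [12].

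### 1.2 Results

Let $\mathcal P_0$ be the set of centred probability measures $\mu$ with variance $v=v(\mu)\in(0,\infty)$. Put
$$\Sigma(\mu)=\iint\log|s-t|\,d\mu(s)\,d\mu(t),\qquad h_\nu(v)=\inf\{\mathrm{KL}(\eta\|\nu):\operatorname{Var}\eta=v\},$$
where KL is relative entropy. Our rate function is
$$I_\nu(\mu)=\frac12\Big(\frac12\log v-\frac14-\Sigma(\mu)\Big)+\frac12\,h_\nu(v),\qquad\mu\in\mathcal P_0. \tag{1}$$
The bracket is nonnegative and invariant under dilations, and it vanishes only at semicircle laws. For Gaussian $\nu$, (1) is the rate function of [3] on centred measures. Define
$$F_N(f)=\frac1{N^2}\log\mathbb E\,e^{N\operatorname{Tr}f(X)},\qquad \Psi_\nu(f)=\sup_{\mu\in\mathcal P_0}\Big\{\int f\,d\mu-I_\nu(\mu)\Big\}.$$

We say that *the local LDP holds at* $\mu$ if both the $\liminf$ and the $\limsup$ in $N$ of
$$N^{-2}\log\mathbb P\big(W_1(\mu_X,\mu)<\varepsilon\big)$$
tend to $-I_\nu(\mu)$ as $\varepsilon\to0$. Here $W_1$ is the Wasserstein distance. For bounded entries one may equally use weak neighbourhoods.

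Write $g^{[1]}(s,t)=(g(s)-g(t))/(s-t)$. A continuous function $\psi$ is a *score* of a compactly supported measure $\mu$ if the Schwinger–Dyson equation holds:
$$\iint g^{[1]}\,d\mu\,d\mu=\int\psi g\,d\mu\quad\text{for all polynomials }g. \tag{2}$$
The equilibrium measure of a potential $V$ has score $V'$. In particular $\sigma$ has score $\psi(\lambda)=\lambda$.

**Theorem A (bounded entries).** *Let $\nu$ have compact support. There is $\delta=\delta(\nu)>0$ such that the following hold.*

1. *The local LDP holds at every $\mu\in\mathcal P_0$ that is supported in $[-3,3]$ and has a score with $\|\psi'-1\|_{C^5[-3,3]}\le\delta$. If $\nu$ is the Rademacher law, we also require $v(\mu)=1$.*
2. *$F_N(f)\to\Psi_\nu(f)$ for every Lipschitz $f$ with Sobolev norm $\|f''\|_{H^5(\mathbb R)}\le\delta$.*
3. *Suppose $f\in C_c^\infty(\mathbb R)$ is not a polynomial of degree at most $2$ on $[-2,2]$. For all $y>\int f\,d\sigma$ close enough to $\int f\,d\sigma$,*
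$$\lim_{N\to\infty}\frac1{N^2}\log\mathbb P\Big(\int f\,d\mu_X\ge y\Big)=-\min\Big\{I_\nu(\mu):\int f\,d\mu\ge y\Big\}.$$

For example, part 1 covers $d\mu=(1+tq)\,d\sigma$ for small $t$, where $q$ is any smooth function orthogonal to $1,\lambda,\lambda^2$ in $L^2(\sigma)$. At these measures the rate is the same as for the GOE. The theorem applies to sign matrices and to the normalised adjacency matrix of $G(N,p)$ for each fixed $p\in(0,1)$.

**Theorem B (log-concave entries).** *Let $\nu$ have an even log-concave density.*

1. *$F_N(f)\to\Psi_\nu(f)$ for every concave Lipschitz $f$.*
2. *Let $\mu\in\mathcal P_0$ have compact support and variance $v<1$. Let $a>0$ be such that $e^{-ax^2/2}\nu(dx)$, normalised, has variance $v$. If $\mu$ has a $C^1$ score with $\psi'>1/v-a$ on the convex hull of its support, then the local LDP holds at $\mu$.*
3. *For every closed interval $S$, bounded or not, with $0$ in its interior,*
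$$\lim_{N\to\infty}\frac1{N^2}\log\mathbb P(\operatorname{spec}X\subset S)=-\mathcal I(S),\qquad \mathcal I(S)=\inf\{I_\nu(\mu):\mu(S)=1\}.$$
4. *For every $x\in(0,2)$ we have $N^{-2}\log\mathbb P(\lambda_1\le x)\to-\mathcal R_\nu(x)$, where*
$$\mathcal R_\nu(x)=\min_{0\le s\le1/2}\Big\{\frac14\log(1+2s-4s^2)-\frac s2+\frac{3s^2}2+\frac12h_\nu\Big(x^2\,\frac{1+2s-4s^2}{4(1-s)^2}\Big)\Big\}.$$

Since $\operatorname{Tr}X=0$, we have $\lambda_1>0$ almost surely, so part 4 is the whole lower tail. Expanding the formula at the edge gives
$$\mathcal R_\nu(2-\varepsilon)=\frac{\varepsilon^3}{24}+\frac{15-4\int x^4d\nu}{256}\,\varepsilon^4+o(\varepsilon^4).$$
The first term matches the left tail of the Tracy–Widom law. The second shows that the lower tail is not universal, even among laws whose upper tail is universal by [13].

To our knowledge these are the first exact rates at speed $N^2$ for Wigner matrices with general non-Gaussian entries.

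**What is not proved.** We do not prove an LDP on the whole space of probability measures, and (1) cannot be the answer there. For a sign matrix, the event that the last $\varepsilon N$ rows consist of plus signs has probability at least $2^{-\varepsilon N^2}$. It produces a limiting measure near $\sigma$ with an atom at $0$, where (1) is infinite. So some regularity of $\mu$ is necessary in Theorem A. This agrees with the picture of Cugliandolo, Kurchan, Parisi and Ritort [9]. For a quartic matrix model they argued by a diagrammatic expansion that sign entries and spherical entries give the same free energy at high temperature. They found crystalline and glassy phases at low temperature.

### 1.3 Method

We tilt the law of $X$ by $e^{N\operatorname{Tr}f(X)}$ and remove three rows, as in the cavity method for spin glasses. The removed rows interact through finitely many bilinear forms, and the interaction is asymptotically quadratic in these forms. A Poincaré inequality makes the forms Gaussian when the rows are decoupled (Section 2). A finite-dimensional Gaussian computation then gives equation (2), with one parameter determined by $\nu$ (Section 3). Section 4 identifies the solution as the maximiser in $\Psi_\nu$. Sections 5 and 6 deduce the theorems.

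Constants $C,c$ never depend on $N$.

## 2. A Poincaré inequality and a central limit theorem

In Sections 2–5, $\nu$ is supported in $[-K,K]$ and $f$ is Lipschitz and $C^2$. The pair $(\nu,f)$ is *admissible* in either of two cases.

* **(A)** $\nu$ has mean $0$ and variance $1$, and $\|f''\|_{H^5}<\delta_0$. Here $\delta_0=\delta_0(K)$ is a sufficiently small constant.
* **(B)** $\nu$ has an even density $e^{-U}$ on $[-K,K]$, the function $U-\kappa x^2/2$ is convex for some $\kappa>0$, and $f$ is concave. Here the variance of $\nu$ is arbitrary.

Write $x^{i\to s}$ for $x$ with its $i$th coordinate replaced by $s$. For a continuous $H$ on $[-K,K]^n$, put $J_{ii}=0$ and, for $i\ne j$,
$$J_{ij}(x;s,t)=H(x^{i\to s,\,j\to t})-H(x^{i\to s})-H(x^{j\to t})+H(x).$$
Let $\|H\|_*$ be the supremum, over $x,y,y'\in[-K,K]^n$, of the operator norm of the matrix $(J_{ij}(x;y_i,y'_j))_{i,j}$.

For binary spins, a result like the next lemma is in [1]. Our proof uses the Bochner method of Boudou, Caputo, Dai Pra and Posta [5]. See [18] for related criteria.

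**Lemma 1.** *There is an absolute constant $\varepsilon_0>0$ with the following property. If $\|H\|_*\le\varepsilon_0$, the probability measure $\pi\propto e^H\nu^{\otimes n}$ satisfies*
$$\operatorname{Var}_\pi F\le2\mathcal E(F),\qquad \mathcal E(F)=\sum_i\mathbb E_\pi\operatorname{Var}\big(F\mid (x_j)_{j\ne i}\big).$$

*Proof.* Let $p_i(ds|x)=e^{H(x^{i\to s})}\nu(ds)/Z_i(x)$ be the conditional law of $x_i$, and let $E_i$ be the corresponding conditional expectation. Put $\mathcal L=\sum_i(1-E_i)$, so that $\mathcal E(F)=\langle F,\mathcal LF\rangle$.

Sample $x\sim\pi$, and then sample $y_i\sim p_i(\cdot|x)$ independently. With $\nabla_iF=F(x^{i\to y_i})-F(x)$ we have
$$\|\mathcal LF\|^2=\mathcal E(F)+\sum_{i\ne j}\mathbb E[\nabla_iF\,\nabla_jF],\qquad \sum_i\mathbb E(\nabla_iF)^2=2\mathcal E(F).$$

Fix $i\ne j$. With respect to $\nu^{\otimes(n+2)}$, the density of $(x,y_i,y_j)$ is proportional to
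$$e^{H(x)+H(x^{i\to y_i})+H(x^{j\to y_j})}\big/\big(Z_i(x)Z_j(x)\big).$$
The swaps $x_i\leftrightarrow y_i$ and $x_j\leftrightarrow y_j$ generate a group of order four. The geometric mean of the density over this group equals the density multiplied by
$$r_{ij}=e^{\frac34J_{ij}(x;y_i,y_j)}\Big(\mathbb E'e^{J_{ij}(x;y_i',y_j)}\ \mathbb E'e^{J_{ij}(x;y_i,y_j')}\Big)^{-1/2}.$$
Here $\mathbb E'$ averages over a conditionally independent copy $y'$ of $y$. The average of $\nabla_iF\,\nabla_jF$ over the group is $\frac14(\nabla_i\nabla_jF)^2$. Hence $\mathbb E[r_{ij}\nabla_iF\,\nabla_jF]\ge0$.

By Taylor's formula,
$$r_{ij}-1=\tfrac34J_{ij}(x;y_i,y_j)-\tfrac12\mathbb E'J_{ij}(x;y'_i,y_j)-\tfrac12\mathbb E'J_{ij}(x;y_i,y'_j)+\text{error}.$$
The error is at most $C$ times the $\mathbb E'$-average of the sum of the squares of these three values of $J_{ij}$. So its absolute row and column sums are at most $C\varepsilon_0^2$. By the Schur test, the matrix $(r_{ij}-1)_{i\neq j}$ has norm at most $C\varepsilon_0$.

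It follows that $\|\mathcal LF\|^2\ge(1-2C\varepsilon_0)\mathcal E(F)\ge\frac12\langle F,\mathcal LF\rangle$. The operator $\mathcal L$ is bounded and nonnegative, and its kernel consists of the constants. Its spectral gap is therefore at least $\frac12$. ∎

For a pair $e=\{i,j\}$, let $E_e=e_ie_j^T+e_je_i^T$, and let $P_e$ be the projection onto the span of $e_i$ and $e_j$.

**Lemma 2.** *Let $n\le N$ and let $M$ be a fixed symmetric $n\times n$ matrix. Put $H(x)=N\operatorname{Tr}f(M+N^{-1/2}\sum_ex_eE_e)$. Then $\|H\|_*\le C_K\|f''\|_{H^5}$.*

*Proof.* Write $f''(\lambda)=\int e^{i\tau\lambda}\omega(\tau)\,d\tau$. By Cauchy–Schwarz, $\int(1+\tau^4)|\omega|\le C\|f''\|_{H^5}$. Affine functions contribute nothing to $J$. So it suffices to prove $\|H\|_*\le C_K(\tau^2+\tau^6)$ when $f(\lambda)=e^{i\tau\lambda}$.

Let $p,q\ge1$ and $r=p+q$. By Duhamel's formula, $\partial_e^p\partial_{e'}^qH$ equals $N^{1-r/2}(i\tau)^r$ times an average of traces
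$$T_{ee'}=\operatorname{Tr}(A_1U_1A_2U_2\cdots A_rU_r).$$
Here $p$ of the $A_k$ equal $E_e$ and the others equal $E_{e'}$. The $U_k$ are unitary. Neither the $U_k$ nor the order of the letters depends on $e,e'$. In particular $|T_{ee'}|\le2$. We claim that $\|T\|\le2N^{r/2-1}$.

* For $r=2$, this follows from $\|\sum\alpha_eE_e\|_{HS}=\sqrt2\,|\alpha|$.
* For $r=3$, we may assume $T_{ee'}=\operatorname{Tr}(E_eU_1M_{e'}U_3)$ with $M_{e'}=E_{e'}U_2E_{e'}$. Each matrix position lies in the support of at most $N$ of the $M_{e'}$. Hence $\|\sum\beta_{e'}M_{e'}\|_{HS}\le\sqrt{2N}\,|\beta|$, and $\|T\|\le2\sqrt N$.
* For $r\ge4$, the cyclic word passes from $e$ to $e'$ and back. So $|T_{ee'}|\le\|P_eU_kP_{e'}\|_{HS}\|P_{e'}U_lP_e\|_{HS}$ for some $k,l$. Since $\sum_{e'}\|P_eUP_{e'}\|_{HS}^2\le2N$ for unitary $U$, the Schur test gives $\|T\|\le2N$.

Put $u=y-x$ and $u'=y'-x$. For $e\neq e'$, Taylor's formula gives
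$$J_{ee'}(x;y_e,y'_{e'})=\sum_{p,q\ge1,\ p+q\le5}\frac{u_e^p\,(u'_{e'})^q}{p!\,q!}\,\partial_e^p\partial_{e'}^qH(x)+O_K(\tau^6N^{-2}).$$
By the claim, the $(p,q)$ term is a matrix of norm at most $C_K|\tau|^{p+q}$, and deleting its diagonal at most doubles its norm. The remainder has fewer than $N^2$ rows and columns, so its norm is at most $C_K\tau^6$. ∎

Call $H$ *tame* if $\|H\|_*\le\varepsilon_0$ in case (A), and if $H$ is concave in case (B). For an admissible pair, the function $H$ of Lemma 2 is tame. Tameness is preserved by adding a linear function, by freezing coordinates, by convex combinations, and by adding tame functions of disjoint sets of variables.

For a $C^1$ function $F$ with values in a Euclidean space, put
$$\Gamma F(x)=\sum_i\sup_{|s|\le K}|\partial_iF(x^{i\to s})|^2.$$
For every tame $H$, the measure $\pi\propto e^H\nu^{\otimes n}$ satisfies
$$\mathbb E_\pi|F-\mathbb E_\pi F|^2\le C_0\,\mathbb E_\pi\Gamma F. \tag{P}$$
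In case (A) this follows from Lemma 1, with $C_0=8K^2$. In case (B) it follows from the Brascamp–Lieb inequality [6], with $C_0=1/\kappa$. We also use (P) for translates of $\pi$.

The next lemma is related to the generalised central limit theorem for log-concave vectors of Jiang, Lee and Vempala [17]. Our proof is different and allows discrete laws.

**Lemma 3.** *Let $u,y$ be independent centred random vectors of dimension at most $2N$, whose laws are translates of measures with tame $H$. Let $A$ be a matrix with $\|A\|\le C$. Put*
$$\phi(z)=\mathbb E\,e^{i\langle z,Ay\rangle/\sqrt N},\qquad \varsigma^2=N^{-1}\mathbb E\langle u,Ay\rangle^2.$$
*Then $\mathbb E|\phi(u)-e^{-\varsigma^2/2}|^2=O(1/N)$.*

*Proof.* By (P) and centring,
$$\operatorname{Var}\langle\alpha,y\rangle\le C|\alpha|^2,\qquad\operatorname{Var}\langle y,My\rangle\le C\|M\|_{HS}^2.$$
The same bounds hold for $u$ and for $\tilde y=Ay$. Let $S=\mathbb E\tilde y\tilde y^T$. Then $\|S\|\le C$ and $\mathbb E\tilde y_j^4\le C$. By duality, every random variable $\chi$ satisfies
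$$|\mathbb E\chi\tilde y|+\|\mathbb E\chi(\tilde y\tilde y^T-S)\|_{HS}\le C\|\chi\|_{L^2}.$$
Differentiating $\phi$, we obtain, uniformly in $z$,
$$|\nabla\phi|\le CN^{-1/2},\quad\|N\nabla^2\phi+\phi S\|_{HS}\le C,\quad|\partial_j^2\phi|\le CN^{-1},\quad|\partial_j^2\nabla\phi|\le CN^{-3/2}.$$

Let $R(z)=N\nabla\phi(z)+\phi(z)Sz$. For $|z|\le C\sqrt N$ these bounds give $\|\nabla R\|_{HS}\le C$ and $|\partial_j^2R|\le CN^{-1/2}$. So for $t\in[0,1]$ the map $u\mapsto R(tu)$ has $\Gamma\le C$. By (P), and since $u$ is centred, $|\mathbb E\langle u,R(tu)\rangle|\le C\sqrt N$. Therefore
$$\frac d{dt}\mathbb E\phi(tu)=-t\,\mathbb E\Big[\phi(tu)\frac{\langle u,Su\rangle}N\Big]+O(N^{-1/2})=-t\varsigma^2\,\mathbb E\phi(tu)+O(N^{-1/2}).$$
Hence $\mathbb E\phi(u)=e^{-\varsigma^2/2}+O(N^{-1/2})$. Finally $\Gamma\phi\le C/N$, so $\phi(u)$ has variance $O(1/N)$. ∎

## 3. The cavity argument

Fix an admissible pair. Let $\mu\in\mathcal P_0$ have compact support and variance $v$. We call $\mu$ *critical* for $f$ if there are real numbers $m,a$, with $m=0$ in case (B), such that:

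* **(C1)** the probability measure $\eta\propto e^{-a(x-m)^2/2}\nu(dx)$ has mean $m$ and variance $v$;
* **(C2)** with $b=1/v-a$, every polynomial $g$ satisfies $\iint g^{[1]}d\mu\,d\mu=\operatorname{Cov}_\mu(b\lambda-2f',g)$.

Condition (C2) says that $b\lambda-2f'$ is a score of $\mu$ up to an additive constant. Taking $g=\lambda$ gives
$$av=-2\int\lambda f'\,d\mu=-\iint(f')^{[1]}(s,t)\,(s-t)^2\,d\mu\,d\mu. \tag{3}$$
So $-a/2$ is an average of values of $f''$ on the convex hull of the support of $\mu$.

**The tilted measure.** For $|m|\le K$, let $X^{(m)}$ have zero diagonal and off-diagonal entries $(x_{ij}-m)/\sqrt N$. The trace norm of $X-X^{(m)}$ is at most $2K\sqrt N$, so
$$W_1(\mu_X,\mu_{X^{(m)}})\le2K/\sqrt N. \tag{4}$$
Consider the probability measure proportional to $\exp(N\operatorname{Tr}f(X^{(m)}))\,d\mathbb P$. Under it, the mean of $x_{12}$ is a continuous function of $m$ with values in $[-K,K]$. Let $m_N$ be a fixed point of this function, and let $Q_N$ be the corresponding measure. In case (B) we take $m_N=0$, which is a fixed point by invariance under conjugation by diagonal sign matrices.

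The variables $w_{ij}=x_{ij}-m_N$ are centred under $Q_N$, and $Q_N$ is invariant under permutations of the indices. Applying (P) to all linear tilts of $Q_N$ gives $\mathbb E_{Q_N}e^{\langle\alpha,w\rangle}\le e^{C_0|\alpha|^2/2}$. So for each unit vector $u$,
$$Q_N\big(|\langle u,X^{(m_N)}u\rangle|>t\big)\le2e^{-Nt^2/(4C_0)}.$$
A union bound over a $\frac14$-net of the sphere gives a constant $L$, depending only on $C_0$ and not on $f$, such that
$$Q_N\big(\|X^{(m_N)}\|>L\big)\le2e^{-N}. \tag{5}$$

**Proposition 4.** *Suppose that $f$ agrees with a polynomial $f_0$ on $[-L-5K,L+5K]$. Then every subsequence has a further subsequence along which $\mu_X$ converges in $Q_N$-probability, for $W_1$, to a critical measure supported in $[-L,L]$.*

*Proof.* By (4) we may work with $X^{(m_N)}$, which we call $X$ in this proof. Expectations are under $Q_N$. All quantities below are bounded by a power of $N$, so the event in (5) is negligible in every $L^p$.

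**Step 1: moments.** We have
$$\partial_{w_{kl}}\sqrt N(X^r)_{ij}=\sum_{p+q=r-1}\big[(X^p)_{ik}(X^q)_{lj}+(X^p)_{il}(X^q)_{kj}\big].$$
When $\|X\|\le L$, the rows of $X^p$ have bounded length, and changing $w_{kl}$ changes each entry of $X^p$ by $O(N^{-1/2})$. Hence on this event
$$\Gamma\big(\sqrt N(X^r)_{ij}\big)\le C_r. \tag{6}$$
By (P), $(X^r)_{ii}$ has variance $O(1/N)$. Its mean does not depend on $i$. Passing to a subsequence, we may assume that $m_N\to m$, and that there is a centred measure $\mu$ on $[-L,L]$ with $g(X)_{11}\to\int g\,d\mu$ in every $L^p$, for all polynomials $g$. Then $\mu_X\to\mu$ in probability.

For $i\ne j$ put $\xi_{ij}(g)=\sqrt N\,g(X)_{ij}$. For polynomials $g,\tilde g$, we have in $L^2$
$$\frac1N\sum_{j\ne1}\xi_{1j}(g)\xi_{1j}(\tilde g)=(g\tilde g)(X)_{11}-g(X)_{11}\,\tilde g(X)_{11}\to\operatorname{Cov}_\mu(g,\tilde g),$$
$$\frac1N\sum_{j\ne1}\xi_{1j}(g)=N^{-1/2}\big((g(X)\mathbf 1)_1-g(X)_{11}\big)\to0.$$
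The second limit holds because $\mathbb E(g(X)\mathbf 1)_1^2=N^{-1}\mathbb E|g(X)\mathbf 1|^2\le C$.

The first identity and symmetry give $\mathbb E\xi^2\le C$ for $\xi=\xi_{12}(g)$. By (6) and (P), $\operatorname{Var}(\xi^p)\le C\,\mathbb E(1+|\xi|)^{2p-2}$. By induction, all moments of $\xi$ are bounded.

Let $\zeta_j$ denote either $\xi_{1j}(g)$ or $\xi_{1j}(g)\xi_{1j}(\tilde g)-\operatorname{Cov}_\mu(g,\tilde g)$. The $\zeta_j$ are exchangeable and bounded in $L^2$, and their average tends to $0$ in $L^2$. Therefore
$$\mathbb E\,\zeta_2\zeta_3\to0. \tag{7}$$

**Step 2: removing three rows.** Let $B$ be the submatrix of $X$ on $\{4,\dots,N\}$. For $i\le3$, let $y_i=(w_{ik})_{k\ge4}$, and let $X_i$ be the submatrix on $\{i\}\cup\{4,\dots,N\}$. For distinct $i,j\le3$ and $k\ge1$ set
$$Y_{ij}^0=w_{ij},\qquad Y_{ij}^k=\frac{\langle y_i,B^{k-1}y_j\rangle}{\sqrt N},\qquad D_i^k=\frac{\langle y_i,B^{k-1}y_i\rangle}N.$$

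We use formal Laurent series in $1/z$, and write $\operatorname{Res}$ for the coefficient of $z^{-1}$. By the Schur complement formula, the upper $3\times3$ block of $(z-X)^{-1}$ is $S(z)^{-1}$, where
$$S_{ii}=s_i(z)=z-\sum_{k\ge1}D_i^kz^{-k},\qquad S_{ij}=-\frac{Y_{ij}(z)}{\sqrt N},\qquad Y_{ij}(z)=\sum_{k\ge0}Y_{ij}^kz^{-k}.$$

Fix $d\ge\max(1,\deg f_0)$. Regard $Y_{ij}=(Y_{ij}^0,\dots,Y_{ij}^d)$ as a vector in $\mathbb R^{d+1}$. Put $Y=(Y_{12},Y_{13},Y_{23})$ and $D=(D_i^k)_{i\le 3,\,k\le d}$. The interaction between the three rows is
$$\Delta=N\Big(\operatorname{Tr}f(X)-\sum_{i\le3}\operatorname{Tr}f(X_i)+2\operatorname{Tr}f(B)\Big).$$

If $\|B\|\le L$, then $\|X\|\le L+5K$ whatever the three rows are, so we may replace $f$ by $f_0$. For any matrix $M$,
$$\operatorname{Tr}\big(f_0(M)-f_0(0)\big)=-\operatorname{Res}\big[f_0'(z)\log\det(1-M/z)\big].$$
Also $\det(z-X)=\det(z-B)\det S$ and $\det(z-X_i)=\det(z-B)\,s_i$. Hence, when $\|B\|\le L$,
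$$\Delta=-N\operatorname{Res}\Big[f_0'\,\log\Big(1-\sum_{i<j}\frac{Y_{ij}(z)^2}{Ns_is_j}-\frac{2Y_{12}(z)Y_{13}(z)Y_{23}(z)}{N^{3/2}s_1s_2s_3}\Big)\Big]=N\,P\Big(\frac Y{\sqrt N},D\Big). \tag{8}$$
Here $P$ is a polynomial independent of $N$, and each of its monomials has degree at least two in the first argument.

Let $G(z)=\sum_{k\ge0}z^{-k-1}\int\lambda^kd\mu$ and $\Xi_{ij}(z)=\sum_{k\ge0}z^{-k-1}\xi_{ij}(\lambda^k)$. By Step 1, $S^{-1}$ has diagonal entries $G+o(1)$ and off-diagonal entries $\Xi_{ij}/\sqrt N$. Inverting this matrix gives
$$s_i=1/G+o(1),\qquad Y_{ij}(z)=\Xi_{ij}(z)/G(z)^2+o(1),$$
coefficientwise and in every $L^p$. In particular all moments of $Y$ are bounded.

For $\mathsf y\in\mathbb R^{d+1}$ write $\mathsf y(z)=\sum_k\mathsf y^kz^{-k}$. For $\deg g\le d$, define linear forms and a quadratic form by
$$\ell_g(\mathsf y)=\operatorname{Res}\big[g\,G^2\,\mathsf y(z)\big],\qquad q(\mathsf y)=\operatorname{Res}\big[f_0'\,G^2\,\mathsf y(z)^2\big].$$
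We have shown that, in every $L^p$,
$$\xi_{ij}(g)=\ell_g(Y_{ij})+o(1),\qquad\Delta=\sum_{i<j}q(Y_{ij})+o(1). \tag{9}$$
Writing $\partial_0$ for the derivative in $\mathsf y^0$, we also have
$$\ell_\lambda(\mathsf y)=\mathsf y^0,\qquad\partial_0\ell_g=\operatorname{Res}[gG^2]=\iint g^{[1]}d\mu\,d\mu,\qquad\partial_0q=2\ell_{f_0'}. \tag{10}$$

**Step 3: decoupling the rows.** Fix $B$ with $\|B\|\le L$. For $t\in[0,1]$, let $Q_B^t$ be the measure on the first three rows with Hamiltonian
$$H=tN\operatorname{Tr}f(X)+(1-t)N\sum_{i\le3}\operatorname{Tr}f(X_i).$$
This $H$ is tame, and $dQ_B^t\propto e^{t\Delta}dQ_B^0$. The measure $Q_B^1$ is the conditional law given $B$ under $Q_N$. Under $Q_B^0$, the vectors $y_1,y_2,y_3$ and the entries $w_{12},w_{13},w_{23}$ are all independent. The $y_i$ are identically distributed, and each $w_{ij}+m_N$ has law $\nu$.

The definitions give the pointwise bounds
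$$|Y|\le C\sqrt N,\qquad|D|\le C,\qquad\Gamma Y\le C,\qquad\Gamma D\le C/N.$$
By (8), $|\Delta|\le C|Y|^2$, and each partial derivative satisfies $|\partial\Delta|\le C|Y|(|\partial Y|+\sqrt N|\partial D|)$. Changing one coordinate changes $Y$ by at most $C$. Hence
$$\Gamma\Delta+\Gamma(|Y|^2)\le C(1+|Y|^2).$$
By (P) and Cauchy–Schwarz,
$$\Big|\frac d{dt}\mathbb E_B^t|Y|^2\Big|=\big|\operatorname{Cov}_B^t(|Y|^2,\Delta)\big|\le C\,\mathbb E_B^t(1+|Y|^2).$$
Gronwall's lemma now gives
$$\mathbb E_B^0|Y|^2\le C\big(1+\mathbb E_B^1|Y|^2\big). \tag{11}$$

**Step 4: the conditional limit law.** Let $\mathcal B_N(R)$ be the set of $B$ such that
$$\|B\|\le L,\qquad\mathbb E_B^1|Y|^6\le R,\qquad\mathbb E_B^1\Big|\Delta-\sum_{i<j}q(Y_{ij})\Big|\le\varepsilon_N.$$
By (9) and Markov's inequality, we can choose $\varepsilon_N\to0$ so that $\limsup_NQ_N(B\notin\mathcal B_N(R))\le C/R$. Let $\nu_m$ be the law of $x-m$ for $x\sim\nu$.

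*Claim.* Let $B_N\in\mathcal B_N(R)$ along some subsequence. Along a further subsequence, the law of $Y$ under $Q^1_{B_N}$ converges to $\pi^{\otimes3}$, where
$$\pi(dw,dW)\propto e^{q(w,W)}\,\nu_m(dw)\,\gamma(dW) \tag{12}$$
is a probability measure and $\gamma$ is a possibly degenerate Gaussian law on $\mathbb R^d$.

To prove this, work first under $Q_B^0$ with $B=B_N$. By (11), $Y$ is bounded in $L^2$. Let $\bar y$ be the common mean of the $y_i$. Since $\mathbb E_B^0Y_{12}^1=|\bar y|^2/\sqrt N$, we have $|\bar y|^2=O(\sqrt N)$. By (P), the cross terms $\langle\bar y,B^{k-1}(y_j-\bar y)\rangle/\sqrt N$ tend to $0$ in $L^2$. So for $k\ge1$, up to $o(1)$, the variable $Y_{ij}^k$ is a bounded constant plus $\langle y_i-\bar y,B^{k-1}(y_j-\bar y)\rangle/\sqrt N$.

A linear combination of these centred terms has the form
$$N^{-1/2}\sum_{i<j}\langle y_i-\bar y,A_{ij}(y_j-\bar y)\rangle,\qquad\|A_{ij}\|\le C.$$
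Its three summands are uncorrelated. To compute its characteristic function, integrate over $y_3$ using Lemma 3 with $u=(y_1-\bar y,y_2-\bar y)$, and then over $y_2$ using Lemma 3 again. This shows that, along a subsequence, the law of $Y$ under $Q_B^0$ converges to $(\nu_m\otimes\gamma)^{\otimes3}$ for some Gaussian law $\gamma$.

Now $dQ_B^1=Z_N^{-1}e^\Delta dQ_B^0$, where $Z_N=\mathbb E_B^0e^\Delta$ and $1/Z_N=\mathbb E_B^1e^{-\Delta}$. Since $|\Delta|\le C|Y|^2$ and $Y$ is tight under both measures, $Z_N$ is bounded above and below. We may assume $Z_N\to Z\in(0,\infty)$. On each set $\{|Y|\le T\}$ the two measures are comparable, so $\Delta-\sum q(Y_{ij})\to0$ in $Q_B^0$-probability as well. Thus, for continuous compactly supported $\varphi$,
$$\mathbb E_B^1\varphi(Y)\to Z^{-1}\int\varphi\,e^{\sum q}\,d(\nu_m\otimes\gamma)^{\otimes3}.$$
By tightness the limit is a probability measure. This proves the claim.

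Let $\zeta$ be one of the functions $\ell_g$ or $\ell_g\ell_{\tilde g}-\operatorname{Cov}_\mu(g,\tilde g)$, where $g,\tilde g$ are monomials of degree at most $d$. By the claim and the sixth moment bound,
$$\mathbb E_B^1[\zeta(Y_{12})\zeta(Y_{13})]-\big(\mathbb E_B^1\zeta(Y_{12})\big)^2\to0$$
uniformly on $\mathcal B_N(R)$. This difference is bounded in $L^2(Q_N)$ and $R$ is arbitrary, so its mean tends to $0$. By (7) and (9), it follows that $\mathbb E_B^1\zeta(Y_{12})\to0$ in $L^2(Q_N)$.

For a large fixed $R$ we can therefore choose $B_N\in\mathcal B_N(R)$ with $\mathbb E^1_{B_N}\zeta(Y_{12})\to0$ for each of the finitely many $\zeta$. The claim then gives a measure $\pi$ of the form (12) such that
$$\mathbb E_\pi\ell_g=0,\qquad\mathbb E_\pi\ell_g\ell_{\tilde g}=\operatorname{Cov}_\mu(g,\tilde g)\qquad(\deg g,\deg\tilde g\le d). \tag{13}$$

**Step 5: a Gaussian computation.** Write $W=W_0+\Theta Z$ under $\gamma$, with $Z$ standard Gaussian. The quadratic part of $Z\mapsto q(w,W_0+\Theta Z)-|Z|^2/2$ does not depend on $w$. It is negative definite, because (12) has finite mass. So $\mathcal Z(w)=\int e^{q(w,W)}\gamma(dW)$ is finite for every real $w$.

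The measure $e^{q(w,W)}\gamma(dW)/\mathcal Z(w)$ is Gaussian. Its mean is affine in $w$, and its covariance does not depend on $w$. Write $\langle\cdot\rangle_w$ and $\operatorname{Cov}_w$ for expectation and covariance under it.

Since $\ell_\lambda=w$, (13) says that $w$ has mean $0$ and variance $v=v(\mu)$ under $\pi$. Its law is equivalent to $\nu_m$, so $v>0$. Because $\langle\ell_g\rangle_w$ is affine in $w$, (13) also gives
$$\langle\ell_g\rangle_w=\beta_gw,\qquad\beta_g=\frac{\operatorname{Cov}_\mu(\lambda,g)}v,\qquad\operatorname{Cov}_w(\ell_g,\ell_{f_0'})=\operatorname{Cov}_\mu(g,f')-v\beta_g\beta_{f_0'}.$$

Put $a=-2\beta_{f_0'}$, which does not depend on $d$. By (10),
$$(\log\mathcal Z)'(w)=2\langle\ell_{f_0'}\rangle_w=-aw.$$
So the law of $w$ is proportional to $e^{-aw^2/2}\nu_m(dw)$. This is (C1).

Differentiating $\langle\ell_g\rangle_w$ in $w$ and using (10) gives
$$\beta_g=\iint g^{[1]}d\mu\,d\mu+2\operatorname{Cov}_w(\ell_g,\ell_{f_0'})=\iint g^{[1]}d\mu\,d\mu+2\operatorname{Cov}_\mu(g,f')+av\beta_g.$$
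This is (C2) for $\deg g\le d$. Since $d$ is arbitrary, $\mu$ is critical. ∎

## 4. The variational problem

The first lemma is a form of the displacement convexity of logarithmic energy.

**Lemma 5.** *If $\mu$ has score $\psi$, then $\mu$ has no atoms and $\Sigma(\mu)>-\infty$. For every nondecreasing $T\in L^2(\mu)$,*
$$\Sigma(T_\#\mu)\le\Sigma(\mu)+\int\psi(\lambda)\,(T(\lambda)-\lambda)\,d\mu.$$

*Proof.* Equation (2) extends to $g\in C^1$. If $g$ is nondecreasing with values in $[0,1]$, it gives $\mu(\{s\})^2g'(s)\le\int|\psi|\,d\mu$. So there are no atoms. Truncating and mollifying $T$, we get $\iint T^{[1]}d\mu\,d\mu\le\int\psi T\,d\mu$ from Fatou's lemma. Also $\int\psi\lambda\,d\mu=1$. Now integrate
$$\log|T(s)-T(t)|\le\log|s-t|+T^{[1]}(s,t)-1.$$
Choosing $T$ with $T_\#\mu=\sigma$ shows that $\Sigma(\mu)>-\infty$. ∎

We also use an inequality of Cordero-Erausquin, Fradelizi and Maurey [8]. Let $\pi$ be a probability measure on a Euclidean space whose density is $e^{-\beta|x|^2/2}$ times a log-concave function. If $\mathbb E_\pi\nabla F=0$, then $\operatorname{Var}_\pi F\le\frac1{2\beta}\mathbb E_\pi|\nabla F|^2$. In particular, if $\pi$ is centred,
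$$\operatorname{Var}_\pi|x|^2\le\frac2\beta\,\mathbb E_\pi|x|^2. \tag{14}$$

Let $\varrho$ be log-concave, and suppose that the measures $\pi\propto\varrho\, e^{-\beta|x|^2/2}$ are centred for all $\beta>0$. As a function of $\log\beta$, the quantity $\log\int\varrho\, e^{-\beta|x|^2/2}$ has second derivative
$$\frac{\beta^2}4\operatorname{Var}_\pi|x|^2-\frac\beta2\,\mathbb E_\pi|x|^2.$$
By (14) it is concave in $\log\beta$, as in [8]. It is strictly concave if $\varrho$ is strongly log-concave.

**Lemma 6.** *Let $f$ be concave and Lipschitz. Then*
$$\mathcal G(\beta)=\sup_{\mu\in\mathcal P_0}\Big\{2\int f\,d\mu+\Sigma(\mu)-\frac\beta2v(\mu)\Big\},\qquad \beta>0,$$
*is a concave function of $\log\beta$.*

*Proof.* Let
$$Z_N(\beta)=\int\exp\Big(N\operatorname{Tr}f(M)-\frac{\beta N}4\operatorname{Tr}M^2\Big)dM,$$
where the integral is over traceless symmetric matrices. The corresponding probability measure is centred, by orthogonal invariance. So $\log Z_N$ is concave in $\log\beta$.

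Let $W$ be a GOE matrix, with density proportional to $e^{-N\operatorname{Tr}W^2/4}$, and let $W_0$ be its traceless part. With $d_N=N(N+1)/2-1$,
$$Z_N(\beta)=c_N\,\beta^{-d_N/2}\,\mathbb E\exp\big(N\operatorname{Tr}f(W_0/\sqrt\beta)\big).$$
By [3], $\mu_W$ satisfies an LDP at speed $N^2$ with rate $\frac14\int\lambda^2d\mu-\frac12\Sigma(\mu)-\frac38$. This LDP holds for $W_1$, because $N^{-1}\operatorname{Tr}W^2$ is exponentially tight. The quantity $N^{-1}\operatorname{Tr}f(W_0/\sqrt\beta)$ is a $W_1$-continuous function of $\mu_W$, bounded above by $f(0)$. Varadhan's lemma gives
$$N^{-2}\log(Z_N(\beta)/c_N)\to\tfrac12\mathcal G(\beta)+\tfrac38.$$
Concavity passes to the limit. ∎

**Proposition 7.** *For an admissible pair, a critical measure is the unique maximiser in $\Psi_\nu(f)$.*

*Proof.* Let $\mu$ be critical, with parameters $v,m,a,b,\eta$. Let $\mu'\in\mathcal P_0$ have $I_\nu(\mu')<\infty$ and variance $v'=\rho^2v$. Then $v'\le K^2$. We must show that
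$$\mathcal D=2\int f\,d(\mu'-\mu)+\big(\Sigma(\mu')-\Sigma(\mu)-\log\rho\big)-\big(h_\nu(v')-h_\nu(v)\big)$$
is negative unless $\mu'=\mu$. Let $T$ be the nondecreasing map with $T_\#\mu=\mu'$. Let $\eta'$ be any law on $[-K,K]$ with variance $v'$, and let $m'$ be its mean.

*Case (A).* Put $\varepsilon=\|f''\|_\infty\le C\delta_0$. By (3), $|a|\le2\varepsilon$. By (C1), both $v$ and $b$ are $1+O_K(\varepsilon)$. We have
$$\mathrm{KL}(\eta'\|\nu)-\mathrm{KL}(\eta\|\nu)=\mathrm{KL}(\eta'\|\eta)-\tfrac a2(v'-v)-\tfrac a2(m'-m)^2.$$
By Pinsker's inequality, $\mathrm{KL}(\eta'\|\eta)\ge c_K\big((v'-v)^2+(m'-m)^2\big)$. For small $\delta_0$ it follows that $h_\nu(v)=\mathrm{KL}(\eta\|\nu)$ and
$$h_\nu(v')-h_\nu(v)\ge-\tfrac{av}2(\rho^2-1)+c_Kv^2(\rho-1)^2.$$

Write $T=\rho(\lambda+e)$, with inner products taken in $L^2(\mu)$. Then $e$ is centred, $\langle\lambda,e\rangle=-\|e\|^2/2$, and $\|T-\lambda\|^2=v(\rho-1)^2+\rho\|e\|^2$. Lemma 5, applied to $\lambda+e$, gives
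$$\Sigma(\mu')-\Sigma(\mu)-\log\rho\le-\tfrac b2\|e\|^2-2\langle f',e\rangle.$$
Taylor's formula and (3) give
$$2\int f\,d(\mu'-\mu)\le-av(\rho-1)+2\rho\langle f',e\rangle+\varepsilon\|T-\lambda\|^2.$$
Combining the three estimates,
$$\mathcal D\le-\tfrac b2\|e\|^2-c_Kv^2(\rho-1)^2+\tfrac{av}2(\rho-1)^2+2(\rho-1)\langle f',e\rangle+\varepsilon\|T-\lambda\|^2.$$
Since $|\langle f',e\rangle|\le\varepsilon\sqrt v\,\|e\|$, the last three terms sum to at most $C_K\varepsilon\big(\|e\|^2+(\rho-1)^2\big)$. For small $\delta_0$ we get $\mathcal D<0$ unless $e=0$ and $\rho=1$.

*Case (B).* By (3), $a\ge0$. The Brascamp–Lieb inequality for $\eta$ gives $v\le1/(a+\kappa)$, so $b>0$. The function $2f-b\lambda^2/2$ is strictly concave. By Lemma 5, $\mu$ is therefore the unique maximiser in $\mathcal G(b)$.

In particular $\mathcal G(\beta)\ge\mathcal G(b)-\frac v2(\beta-b)$ for all $\beta>0$. With Lemma 6, this shows that $\mathcal G'(b)=-v/2$ and that $\mathcal G(b/\rho^2)\le\mathcal G(b)+bv\log\rho$. Testing $\mathcal G(b/\rho^2)$ with $\mu'$ gives
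$$2\int f\,d(\mu'-\mu)+\Sigma(\mu')-\Sigma(\mu)\le bv\log\rho.$$
If $\rho=1$, this inequality is strict unless $\mu'=\mu$.

Let $\Lambda(\alpha)=\log\int e^{-\alpha x^2/2}d\nu$. The integral $\int e^{-\alpha(x-m')^2/2}d\nu$ is even and log-concave in $m'$, so it is largest at $m'=0$. The variational formula for relative entropy then gives
$$\mathrm{KL}(\eta'\|\nu)\ge-\tfrac{av}2-\Lambda(a/\rho^2),$$
with equality for $\eta'=\eta$. Thus
$$h_\nu(v)=-\tfrac{av}2-\Lambda(a). \tag{15}$$
If $a>0$, then $\Lambda$ is strictly concave in $\log\alpha$ and $\Lambda'(a)=-v/2$. Hence
$$h_\nu(v')-h_\nu(v)>-av\log\rho\qquad\text{for }\rho\ne1.$$
If $a=0$, the same inequality follows from Pinsker's inequality. Since $av+bv=1$, we conclude that $\mathcal D<0$ unless $\mu'=\mu$. ∎

## 5. Admissible pairs and the proof of Theorem A

**Theorem 8.** *An admissible pair has a unique critical measure $\mu_f$. Moreover $F_N(f)\to\Psi_\nu(f)$, and the local LDP holds at $\mu_f$.*

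*Proof.* Uniqueness follows from Proposition 7.

Suppose first that $f$ is a polynomial on $[-L-5K,L+5K]$. For $t\in[0,1]$, the pair $(\nu,tf)$ is admissible. By Propositions 4 and 7, $\mu_{tf}$ exists and $\mu_X\to\mu_{tf}$ under the measure $Q_N$ built from $tf$. By Jensen's inequality and (4),
$$\liminf_N\big(F_N(sf)-F_N(tf)\big)\ge(s-t)\int f\,d\mu_{tf},\qquad s,t\in[0,1].$$
The same lower bound holds for $\Psi_\nu(sf)-\Psi_\nu(tf)$, because $\mu_{tf}$ is a maximiser. In particular $\int f\,d\mu_{tf}$ is nondecreasing in $t$. Since $F_N(0)=\Psi_\nu(0)=0$, upper and lower Riemann sums give
$$\lim_NF_N(f)=\int_0^1\!\!\int f\,d\mu_{tf}\,dt=\Psi_\nu(f).$$

Let $\mathcal A=\{W_1(\mu_X,\mu_f)<\varepsilon\}$. Since $Q_N(\mathcal A)\to1$, undoing the tilt gives
$$N^{-2}\log\mathbb P(\mathcal A)=F_N(f)-\int f\,d\mu_f+O(\varepsilon)+o(1).$$
This is the local LDP at $\mu_f$.

For general $f$, choose admissible $f_n$ that are polynomial on $[-L-5K,L+5K]$, with $f_n(0)\to f(0)$, and with $f_n'\to f'$ and $f_n''\to f''$ uniformly on $\mathbb R$. They are built as follows.

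* In case (A), take $f_n=f+\chi\cdot(p_n-f)$. Here $\chi$ is a smooth cutoff equal to $1$ on the interval, and the polynomials $p_n$ converge to $f$ in $H^7$ on the support of $\chi$.
* In case (B), replace $f''$ on the interval by its Bernstein polynomials. These are nonpositive and have the same endpoint values as $f''$.

All relevant measures have second moment at most $K^2$. So $F_N(f_n)\to F_N(f)$ uniformly in $N$, and $\Psi_\nu(f_n)\to\Psi_\nu(f)$. Hence $F_N(f)\to\Psi_\nu(f)$.

The measures $\mu_{f_n}$ are supported in $[-L,L]$, and their parameters $m,a$ are bounded, by (C1) and (3). Conditions (C1) and (C2) pass to subsequential limits. So $\mu_f$ exists, $\mu_{f_n}\to\mu_f$, and
$$I_\nu(\mu_{f_n})=\int f_n\,d\mu_{f_n}-\Psi_\nu(f_n)\to I_\nu(\mu_f).$$
The lower bounds at $\mu_{f_n}$ therefore give the lower bound at $\mu_f$. The upper bound is Chebyshev's inequality:
$$N^{-2}\log\mathbb P(\mathcal A)\le F_N(f)-\int f\,d\mu_f+O(\varepsilon).\qquad∎$$

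**Proof of Theorem A.** Part 2 is contained in Theorem 8.

For part 1, taking $g=\lambda$ in (2) gives $|1/v-1|\le\delta$. We need $m$ and $a=O(\delta)$ satisfying (C1). For the Rademacher law take $m=a=0$. Otherwise consider the map
$$(m,a)\mapsto\big(\operatorname{mean}\eta-m,\ \operatorname{Var}\eta\big).$$
It sends $(0,0)$ to $(0,1)$, and its Jacobian determinant there is $\frac12\operatorname{Var}_\nu(x^2)>0$. The inverse function theorem provides $m$ and $a$.

Define $f$ on $[-3,3]$ by $2f'=(1/v-a)\lambda-\psi$. Extend $f''$ to a compactly supported function with $\|f''\|_{H^5}=O(\delta)$. For small $\delta$, the pair $(\nu,f)$ is admissible and $\mu=\mu_f$. Theorem 8 applies.

For part 3, choose $t_0>0$ such that $(\nu,t_0f)$ is admissible, and put $y(t)=\int f\,d\mu_{tf}$ for $t\in[0,t_0]$. This function is nondecreasing. It is continuous, because limits of critical measures are critical and critical measures are unique. Also $y(0)=\int f\,d\sigma$.

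Suppose that $y(t_0)=y(0)$. Then $\sigma$ is a maximiser for $t_0f$, so it is critical. By (C2), $f'$ is then affine on $[-2,2]$, which we excluded. So $y(t_0)>y(0)$.

Given $y\in(y(0),y(t_0))$, let $t$ be the largest solution of $y(t)=y$. If $\int f\,d\mu\ge y$, then
$$I_\nu(\mu)\ge ty-\Psi_\nu(tf)=I_\nu(\mu_{tf}).$$
So the minimum in the statement is $I_\nu(\mu_{tf})$. Chebyshev's inequality gives the upper bound. The local LDP at $\mu_{sf}$, with $s\downarrow t$, gives the lower bound. ∎

## 6. Proof of Theorem B

Let $\nu=e^{-U}dx$ be even and log-concave, with variance $1$. Put
$$\nu_k=Z_k^{-1}e^{-x^2/k}\,\mathbf 1_{|x|\le k}\,\nu.$$
Then $Z_k\uparrow1$, and each $\nu_k$ is as in case (B). Write $\mathbb P_k$ and $F_N^k$ for the model with entry law $\nu_k$. For concave Lipschitz $f$ we claim that
$$\mathbb P\ge Z_k^{N^2/2}\,\mathbb P_k,\qquad F_N^k(f)+\tfrac12\log Z_k\le F_N(f)\le F_N^k(f). \tag{16}$$

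The first two inequalities follow from $\nu\ge Z_k\nu_k$. For the last, replace $\nu$ by $\nu_k$ one entry at a time. At each stage, the conditional expectation of $e^{N\operatorname{Tr}f(X)}$ given $x_{ij}=s$ is log-concave in $s$, by Prékopa's theorem. It is even, by conjugation with a diagonal sign matrix. So it is nonincreasing in $|s|$, as is $d\nu_k/d\nu$. By Chebyshev's association inequality, the replacement does not decrease the expectation.

### Part 1

By mollifying, we may assume $f\in C^2$. By Theorem 8 and (16), it suffices to show that $\Psi_{\nu_k}(f)\to\Psi_\nu(f)$.

Since $h_\nu\le h_{\nu_k}-\log Z_k$, we have $\limsup_k\Psi_{\nu_k}(f)\le\Psi_\nu(f)$. Conversely, take $\mu\in\mathcal P_0$ and a law $\eta$ of the same variance with $\mathrm{KL}(\eta\|\nu)<\infty$. Let $\eta_k$ be $\eta$ conditioned on $[-k,k]$. Then $\operatorname{Var}\eta_k\to\operatorname{Var}\eta$ and $\mathrm{KL}(\eta_k\|\nu_k)\to\mathrm{KL}(\eta\|\nu)$. Dilating $\mu$ to have variance $\operatorname{Var}\eta_k$ shows that $\liminf_k\Psi_{\nu_k}(f)\ge\Psi_\nu(f)$.

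### Part 2

For large $k$ there are $a_k\to a$ such that $e^{-a_kx^2/2}\nu_k$, normalised, has variance $v$. By the hypothesis on $\psi'$, there is a concave Lipschitz $C^2$ function $f_k$ with $2f_k'=(1/v-a_k)\lambda-\psi$ on the support of $\mu$. Then $\mu$ is critical for $(\nu_k,f_k)$.

Theorem 8 and (16) give the lower bound $-I_{\nu_k}(\mu)+\frac12\log Z_k$ in the local LDP. With Chebyshev's inequality they give the upper bound $-I_{\nu_k}(\mu)$. The derivation of (15) applies to any even log-concave law, so $h_{\nu_k}(v)\to h_\nu(v)$. Let $k\to\infty$.

### Part 3

Put $\vartheta(v)=h_\nu(v)+\frac12\log v$, so that $2I_\nu(\mu)=\vartheta(v)-\Sigma(\mu)-\frac14$. We use three facts.

* $h_\nu$ is nonincreasing on $(0,1]$. Indeed, mixing $\eta$ with $\nu$ moves its variance continuously to $1$ without increasing its relative entropy.
* $\vartheta$ is nondecreasing. Indeed, contracting $\eta$ by a factor $\rho<1$ increases $\mathrm{KL}(\eta\|\nu)$ by at most $-\log\rho$, because $U(\rho x)\le U(x)$.
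* $\vartheta$ is bounded below, because $\mathrm{KL}(\eta\|\nu)\ge U(0)-\frac12\log(2\pi e\operatorname{Var}\eta)$.

The first two facts imply that $\vartheta$ is finite and continuous on $(0,1]$. In particular $\mathcal I(S)<\infty$, as a small semicircle law shows. They also give
$$\mathcal I(\rho S)\le\mathcal I(S)-\tfrac12\log\rho\qquad(0<\rho<1). \tag{17}$$

*Upper bound.* Let $\varphi\ge0$ be convex, Lipschitz and $C^2$, and vanish exactly on $S$. By part 1, for every $t>0$,
$$\limsup_NN^{-2}\log\mathbb P(\operatorname{spec}X\subset S)\le\Psi_\nu(-t\varphi).$$
Let $\mu_t$ attain $\Psi_\nu(-t\varphi)$ up to $1/t$. We may assume $v(\mu_t)\le1$, since contracting to variance $1$ increases neither $\int\varphi\,d\mu_t$ nor $I_\nu(\mu_t)$. We have
$$t\int\varphi\,d\mu_t+I_\nu(\mu_t)\le\mathcal I(S)+1/t.$$
Take a weak limit $\mu$ along a sequence $t\to\infty$. It is centred and supported in $S$, and $v(\mu)\le\liminf v(\mu_t)$. Since the second moments are bounded, $\Sigma(\mu)\ge\limsup\Sigma(\mu_t)$. This is finite because $\vartheta$ is bounded below. So $\mu\in\mathcal P_0$ and $I_\nu(\mu)\le\liminf I_\nu(\mu_t)$. Hence $\inf_t\Psi_\nu(-t\varphi)\le-\mathcal I(S)$.

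*Lower bound.* Fix $k$ and $\rho<1$. Write $S_u=\rho S+[-u,u]$, and choose $r>0$ with $S_{3r}\subset S$. Now let $\varphi$ be as above but vanish exactly on $\rho S$. Let $L$ be the constant in (5) for $\nu_k$, and let $0<\varepsilon<r/L$. Let $\mathcal A$ be the event that $\|X\|\le L$ and at most $\varepsilon N$ eigenvalues lie outside $S_r$.

Outside $S_r$ we have $\varphi\ge c>0$. Applying (5) with $f=-t\varphi$ gives, for large $N$,
$$\mathbb P_k(\mathcal A)\ge\tfrac12e^{N^2F_N^k(-t\varphi)}-e^{-ct\varepsilon N^2}.$$
By (16) and part 1, $\liminf_NF_N^k(-t\varphi)\ge-\mathcal I(\rho S)$. Taking $t$ large, we get
$$\mathbb P_k(\mathcal A)\ge\exp\big(-N^2(\mathcal I(\rho S)+o(1))\big).$$

It remains to remove the outliers. Let $\mathcal K$ be the set of symmetric matrices of rank at most $\varepsilon N$ and norm at most $L$. On $\mathcal A$ there is $M\in\mathcal K$ with $\operatorname{spec}(X-M)\subset S_r$.

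Every element of $\mathcal K$ has the form $A_1A_2^T$, where $A_1,A_2$ are $N\times\lfloor\varepsilon N\rfloor$ matrices of norm at most $\sqrt L$. By the volumetric bound, $\mathcal K$ has an $r$-net in operator norm with at most $e^{C\varepsilon N^2}$ points, where $C=C(L,r)$. So some deterministic $M\in\mathcal K$ satisfies
$$\Phi(M):=\mathbb P_k\big(\operatorname{spec}(X-M)\subset S_{2r}\big)\ge\exp\big(-N^2(\mathcal I(\rho S)+C\varepsilon+o(1))\big).$$

The function $\Phi$ is log-concave, by Prékopa's theorem. It is also invariant under conjugation by signed permutation matrices. The average of the conjugates of $M$ is the scalar matrix $\bar M=N^{-1}(\operatorname{Tr}M)\,\mathrm{Id}$, whose norm is at most $\varepsilon L<r$. Hence
$$\mathbb P_k(\operatorname{spec}X\subset S)\ge\Phi(\bar M)\ge\Phi(M).$$
Let $N\to\infty$ and then $\varepsilon\to0$. Finally use (16) and (17), and let $k\to\infty$ and $\rho\to1$.

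### Part 4

For $s\in[0,\frac12]$ put $r=x/(1-s)$. Let $\mu_s$ be the law of $r(\cos\phi-s)$, where $\phi\in[0,\pi]$ has density
$$\frac1\pi\big((1-2s)(1-\cos2\phi)+2s(1+\cos\phi)\big).$$
Then $\mathbb E\cos\phi=s$ and $\mathbb E\cos2\phi=s-\frac12$, and the higher cosine moments vanish. So $\mu_s$ is centred, its right endpoint is $x$, and its variance is $v_s=r^2(1+2s-4s^2)/4$. In particular $v_0=x^2/4$ and $v_{1/2}=x^2$.

Let $u_s(\lambda)=\int\log|\lambda-t|\,d\mu_s(t)$. We use the classical expansion
$$\log|\cos\phi-\cos\phi'|=-\log2-\sum_{n\ge1}\frac2n\cos n\phi\,\cos n\phi'.$$
At $\lambda=r(\cos\phi-s)$ it gives
$$u_s(\lambda)=\log\frac r2-2s\cos\phi+\Big(\frac12-s\Big)\cos2\phi=:p_s(\lambda).$$
Here $p_s$ is a polynomial in $\lambda$ of degree at most $2$, and it is affine when $s=\frac12$. Integrating,
$$\Sigma(\mu_s)=\log\frac r2-2s^2-\Big(s-\frac12\Big)^2.$$
Therefore $I_\nu(\mu_s)$ is the expression minimised in the definition of $\mathcal R_\nu(x)$.

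To the left of the support, write $\lambda=-r(\cosh\theta+s)$ with $\theta\ge0$. The corresponding expansion gives $u_s=\log\frac r2+\theta+2se^{-\theta}+(\frac12-s)e^{-2\theta}$. Hence
$$p_s-u_s=2s\sinh\theta+\Big(\frac12-s\Big)\sinh2\theta-\theta\ge0.$$
Since $\Sigma$ is concave, every $\mu\in\mathcal P_0$ supported in $(-\infty,x]$ satisfies
$$\Sigma(\mu)\le\Sigma(\mu_s)+2\int u_s\,d(\mu-\mu_s)\le\Sigma(\mu_s)+2\int p_s\,d(\mu-\mu_s).$$

Let $v=v(\mu)$. There are three cases.

* If $x^2/4\le v\le x^2$, choose $s$ with $v_s=v$. The last integral vanishes, so $I_\nu(\mu)\ge I_\nu(\mu_s)$.
* If $v>x^2$, take $s=\frac12$. The integral vanishes again, and $\vartheta(v)\ge\vartheta(x^2)$. So $I_\nu(\mu)\ge I_\nu(\mu_{1/2})$.
* If $v<x^2/4$, then $I_\nu(\mu)\ge\frac12h_\nu(v)\ge\frac12h_\nu(x^2/4)=I_\nu(\mu_0)$.

Hence $\mathcal I((-\infty,x])=\min_sI_\nu(\mu_s)=\mathcal R_\nu(x)$, and part 3 completes the proof. ∎
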